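\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\oQ}{\overline{\Q}}
\newcommand{\oF}{\overline{\F}}
\newcommand{\oK}{\overline{K}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Yh}{\mathcal{Y}}
\newcommand{\spec}{\mathrm{spec}\,}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\ddiv}{\mathrm{div}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\spz}{\mathrm{sp}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{exmp}[theorem]{Example}
\newtheorem*{defn}{Definition}
\newtheorem*{claim}{Claim}
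\newtheorem*{rem}{Remark}

\begin{document}
\title{Commuting Frobenius lifts at infinitely many primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Schemes with commuting Frobenius lifts at all primes are the geometric counterpart of $\lambda$-rings. Borger \cite{B} proposed them as the schemes over the field with one element, and he expected that those of finite type come from toric varieties. Borger and de Smit \cite{BS2} consider more generally $\Lambda_P$-schemes, where lifts are given only at the primes of a set $P$. In this note we determine the sets $P$ for which every integral flat $\Lambda_P$-scheme of finite type over $\Z$ is uniformized by a torus: they are exactly the infinite sets. No density condition is needed. The main result, Theorem \ref{t6}, asks even less. It suffices that a single Frobenius lift, at a good prime $p$ exceeding the relative dimension by at least two, commutes with Frobenius lifts at infinitely many other primes. These need not commute with each other, and they may be rational maps. The variety is then geometrically birational to a finite quotient of a torus, and for almost all of these primes $l$ the lift at $l$ is induced by the $l$-th power map, up to a translation and a Galois twist. It follows that an infinite commuting family, however sparse, is birationally part of a family of positive density, apart from finitely many of its members.

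For the set of all primes, reduced finite flat $\Lambda$-rings were described in \cite{BS1}. The affine line was treated by Clauwens \cite{C}, using Ritt's work \cite{R} on commuting maps. In higher dimensions Borger \cite{B} showed that the cohomology is of abelian Artin--Tate type. The arguments of \cite{B}, \cite{BS1} and \cite{BS2} rest on Chebotarev's theorem and class field theory, which are not available for sparse sets of primes. On the dynamical side, Dinh and Sibony \cite{DS} uniformized commuting endomorphisms of projective space whose degrees are multiplicatively independent. Ji, Song and Xie \cite{JSX} recently extended this to polarized endomorphisms of normal projective varieties, which they relate to torus torsors over abelian varieties. For polarized lifts two primes therefore suffice for a uniformization in their sense. Without properness there is no polarization, and no finite set of primes suffices, cf.\ Example \ref{t10}.

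Our proof studies the Galois closures of the iterates of the lift at $p$. In dimension one, Galois closures were used for commuting and semiconjugate maps by Pakovich \cite{P}. In section \ref{sec:2} we show that they inherit the other Frobenius lifts. By the first result of section \ref{sec:3} they then carry no holomorphic forms. A fixed point theorem of Haution \cite{Ha}, applied as in Xu's note \cite{X}, shows that the $p$-Sylow subgroups of their geometric Galois groups are abelian. In section \ref{sec:4} the coordinates of the torus are obtained from these groups by Kummer theory. The consequences for $\Lambda_P$-schemes are drawn in section \ref{sec:5}.

\section{Frobenius lifts in towers} \label{sec:2}

Convention: A \emph{model} is an integral scheme $X$, flat and of finite type over $\Z$. We write $K$ for its function field and $d$ for the dimension of $X_{\Q}$. Composita are formed in a fixed algebraic closure $\oK \supset \oQ$. The letters $p$ and $l$ denote primes, and ``almost all'' means ``all but finitely many''.

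An endomorphism $\psi$ of a ring $C$ is a Frobenius lift at $l$ if $\psi(a) - a^l \in lC$ for all $a \in C$. We use the following birational version.

\begin{defn}
Let $X$ be a model with $X_{\F_l} \neq \emptyset$. An endomorphism $\psi$ of the field $K$ is a \emph{Frobenius lift along $X$ at $l$} if it restricts to a Frobenius lift of $\Oh_{X,x}$ for every $x \in X_{\F_l}$.
\end{defn}

For $X = \spec A$ this means that $\psi$ restricts to a Frobenius lift of
\[
A_l = (1 + lA)^{-1} A = \bigcap_{x \in X_{\F_l}} \Oh_{X,x} \; .
\]
The condition passes to every open subscheme which meets $X_{\F_l}$. Given lifts at a set of primes, we may therefore shrink $X$ at the cost of finitely many of them.

A \emph{$\Lambda_P$-structure} on $X$ is a commuting family of endomorphisms $\psi_l : X \to X$ for $l \in P$, such that $\psi_l$ induces the absolute Frobenius on $X_{\F_l}$. If this fibre is non-empty, then $\psi_l$ is dominant. Namely, the closure of its image is a model whose fibre at $l$ has dimension $d$. Hence $\psi_l$ defines a Frobenius lift along $X$.

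Let $C \subset K$ be a normal noetherian domain with fraction field $K$ whose Jacobson radical contains $l$. Let $\psi$ be an endomorphism of $K$ which restricts to a Frobenius lift of $C$. We call a finite extension $E/K$ \emph{good for $C$} if the integral closure $C_E$ of $C$ in $E$ is finite \'etale over $C$ and $\psi$ extends to a Frobenius lift of $C_E$. Such an extension of $\psi$ is injective, since its kernel is a prime ideal lying over $(0)$. It therefore extends to $E$.

\begin{lemma} \label{t1}
a) The extension of $\psi$ to a good field is unique, and it commutes with all $K$-embeddings between good fields.\\
b) Composita and Galois closures of good fields are good. For $l \nmid m$ the field $K(\mu_m)$ is good, and $\psi(\zeta) = \zeta^l$ for $\zeta \in \mu_m$.
\end{lemma}

\begin{proof}
a) Let $\iota : E \to E'$ be a $K$-embedding, and let $\psi_E$ and $\psi_{E'}$ be extensions as above. The maps $\iota \psi_E$ and $\psi_{E'} \iota$ from $C_E$ to $C_{E'}$ agree on $C$ and agree modulo $l$. Since $C_E$ is unramified over $C$, their equalizer is open and closed in the connected scheme $\spec C_{E'}$. It is non-empty, so the maps are equal. Uniqueness is the case $\iota = \mathrm{id}$.

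b) The finite \'etale $C$-algebras $C_E \otimes_C C_{E'}$ and $C \otimes \Z[\mu_m]$ carry Frobenius lifts extending $\psi$, namely $\psi_E \otimes \psi_{E'}$ and $\psi \otimes (\zeta \mapsto \zeta^l)$. For an idempotent $e$ we have $\psi(e) \equiv e$ modulo the Jacobson radical, and hence $\psi(e) = e$. Thus the lifts preserve all direct factors. The integral closures of $C$ in $EE'$ and in $K(\mu_m)$ are such factors. A Galois closure is a compositum of conjugate fields.
\end{proof}

Now fix a prime $p$ and an endomorphism $f$ of $K$. Extend $f$ to an automorphism $F$ of $\oK$ and set $K_n = F^{-n}(K)$. This gives a tower of finite extensions
\[
K = K_0 \subset K_1 \subset K_2 \subset \ldots
\]
in which $K_n/K$ is isomorphic to $K/f^n(K)$. Let $L_n$ be the Galois closure of $K_n(\mu_{p^n})$ over $K$, and set $L_{\infty} = \bigcup_n L_n$.

\begin{prop} \label{t2}
For $l$ in a set $P$ of primes let $\psi_l$ be a Frobenius lift along $X$ which commutes with $f$.\\
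a) For almost all $l \in P$ the map $\psi_l$ extends to an endomorphism of $L_{\infty}$ with the following properties. It preserves every $L_n$ and commutes with $\Gal(L_{\infty}/K)$. It equals $F^{-n} \psi_l F^n$ on $K_n$, and it is the $l$-th power map on $\mu_{p^{\infty}}$.\\
b) For every $n$ there is a model with function field $L_n$ along which Frobenius lifts exist at almost all $l \in P$.
\end{prop}

\begin{proof}
We may assume that $X$ is smooth over $\Z[1/p]$. Since $\psi_l$ commutes with $f$, the endomorphism $F^{-n} \psi_l F^n$ of $K_n$ extends $\psi_l$.

a) Let $\Oh_l$ be the semilocal ring of $X$ at the generic points of $X_{\F_l}$. The rational self-map of $X$ defined by $f$ restricts to a finite \'etale map $U \to V$ between non-empty open subschemes. For almost all $l$, both $U$ and $V$ contain the generic points of $X_{\F_l}$. For these $l$ the ring $\Oh_l$ is finite \'etale over $f(\Oh_l)$. By induction $F^{-n}(\Oh_l)$ is then finite \'etale over $\Oh_l$ for all $n$, and $F^{-n} \psi_l F^n$ is a Frobenius lift of it. Hence all $K_n$ are good for $\Oh_l$, and the assertion follows from Lemma \ref{t1}.

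b) Choose a non-empty open subscheme $V = \spec A$ of $X$ whose normalization $V_n$ in $K_n$ is \'etale over $V$ and is identified by $F^n$ with an open subscheme of $X$. This is possible because $V_n \to V$ is finite and $F^n$ defines a birational map between $V_n$ and $X$. For $l \in P$ with $V_{\F_l} \neq \emptyset$ the map $F^{-n} \psi_l F^n$ is a Frobenius lift along $V_n$. Thus $K_n$ is good for $A_l$, and by Lemma \ref{t1} so is $L_n$. The normalization of $V$ in $L_n$ is the required model.
\end{proof}

Note that the exceptional set of primes in a) does not depend on $n$.

\section{Holomorphic forms and Kummer classes} \label{sec:3}

This section contains the two geometric results on which the main theorem rests. The first is a variant of Borger's theorem \cite{B} on the Hodge numbers of $\Lambda$-schemes. As there, the starting point is that a Frobenius lift acts on \'etale cohomology like the Frobenius. We do not assume that the lifts commute.

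\begin{prop} \label{t3}
Let $X$ be a model along which Frobenius lifts exist at infinitely many primes. Let $Y$ be a smooth projective $\Q$-scheme with function field $K$. Then $H^0(Y, \Omega^j) = 0$ for all $j \ge 1$.
\end{prop}

\begin{proof}
These spaces are birational invariants. By resolution of singularities we may therefore assume that $X = \spec A$ is the complement of a relative normal crossings divisor in a smooth projective $\Z[1/N]$-scheme $\Yh$ with generic fibre $Y$. Choose a prime $l \nmid N$ and a Frobenius lift $\psi$ along $X$ at $l$. Fix $j \ge 1$. Let $h$ be the dimension of the $\Q$-vector space $H = H^0(Y, \Omega^j)$, and let $\delta \in \Q$ be the determinant of the pullback $\psi^*$ on $H$.

The forms which are regular on $\Yh \otimes \Z_{(l)}$ constitute a $\Z_{(l)}$-lattice in $H$. For $a \in A_l$ the differential of $\psi(a)$ is divisible by $l$. If $\omega$ lies in the lattice, then $l^{-j} \psi^* \omega$ is therefore regular on $Y$ and at the generic points of $\Yh_{\F_l}$. By normality it lies in the lattice again. Hence
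\begin{equation} \label{eq:1}
\delta \in l^{jh} \Z_{(l)} \; .
\end{equation}

\begin{claim}
The eigenvalues of $\psi^*$ on $H \otimes \C$ have absolute value $l^{j/2}$.
\end{claim}

There is an element $s \in 1 + lA$ with $\psi(A) \subset A[1/s]$. Thus $\psi$ defines a morphism $U = \spec A[1/s] \to X$. We have $U_{\F_l} = X_{\F_l}$, and on this fibre the morphism is the absolute Frobenius $\Fr$. Choose a birational morphism $\rho : Y' \to Y$ with $Y'$ smooth and projective, such that $\rho$ is an isomorphism over $U_{\Q}$ and $\psi$ extends to a morphism $\psi' : Y' \to Y$. The endomorphism $\Psi = \rho_* \psi'^*$ of $H^j(Y(\C), \Q)$ induces $\psi^*$ on the subspace $H \otimes \C$ of its complexification. Moreover
\begin{equation} \label{eq:2}
(\Psi c)|_U = \psi^* (c|_X) \quad \text{for all classes } c \; .
\end{equation}

We pass to \'etale cohomology with coefficients in $\Q_q$ for a prime $q \neq l$. For every smooth $\Z_{(l)}$-scheme $Z$, local acyclicity provides a specialization map
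\[
\spz_Z : H^j(Z_{\oQ}) \longrightarrow H^j(Z_{\oF_l})
\]
which is functorial in $Z$. It is bijective for the complement of a relative normal crossings divisor in a smooth proper scheme, cf.\ \cite{D3}, Th.\ finitude, Appendice. In particular it is bijective for $\Yh$ and for $X$. Set $r(c) = \spz_X(c|_X)$. Applying $\spz_U$ to \eqref{eq:2} gives
\[
r \circ \Psi = \Fr^* \circ r \; .
\]
The image of $r$ is a $\Fr^*$-equivariant quotient of $H^j(\Yh_{\oF_l})$. The kernel of $r$ is the kernel of restriction to $X$. By the Weil conjectures \cite{D2}, the eigenvalues of $\Psi$ on the quotient of $H^j(Y(\C), \Q)$ by this kernel all have complex absolute value $l^{j/2}$. Finally $H \otimes \C$ injects into $H^j(X(\C), \C)$, by the degeneration of the logarithmic Hodge spectral sequence, \cite{D1} 3.2.13. This proves the claim.

The rational number $\delta$ thus has absolute value $l^{jh/2}$, so its $l$-adic valuation is $jh/2$. Together with \eqref{eq:1} this gives $h = 0$.
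\end{proof}

Next let $E$ be the function field of a smooth projective variety $Y$ over $\oQ$. The group $D = E^{\times}/\oQ^{\times}$ embeds into $\Div(Y)$ and is therefore free abelian. We write it additively. There are inclusions
\[
D \subset D \otimes \Z_p \subset \hat{D} := \varprojlim_{\nu} D/p^{\nu} D = \varprojlim_{\nu} E^{\times}/(E^{\times})^{p^{\nu}} \; .
\]
Every endomorphism $\psi$ of the field $E$ induces an automorphism of $\oQ$, possibly a non-trivial one. It therefore acts on these groups.

\begin{prop} \label{t4}
Assume that $H^1(Y, \Oh_Y) = 0$. Let $\psi$ be an endomorphism of $E$ and let $l \neq p$ be a prime. Then every $x \in \hat{D}$ with $\psi(x) = lx$ lies in $D \otimes \Z_p$.
\end{prop}

\begin{proof}
For a prime divisor $Z$ of $Y$ set $a(Z) = \ord_Z(x) \in \Z_p$. For every $\nu \ge 0$ the set
\[
\Sigma_{\nu} = \{ Z \mid a(Z) \in p^{\nu} \Z_p^{\times} \}
\]
is finite, because $x$ is represented modulo $p^{\nu+1}$ by a rational function. We first show that $\Sigma_{\nu}$ is empty for large $\nu$.

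The extension $E/\psi(E)$ is finite. Hence $\psi$ defines a finite \'etale morphism of schemes $U \to V$ between non-empty open subsets of $Y$. Only finitely many prime divisors do not meet $V$. For large $\nu$ none of them belongs to $\Sigma_{\nu}$. For $Z \in \Sigma_{\nu}$ we can then choose a component of the preimage of $Z \cap V$. Let $Z'$ be its closure in $Y$. Since the morphism is \'etale,
\[
a(Z) = \ord_{Z'}(\psi(x)) = l \, a(Z') \; .
\]
As $l$ is a $p$-adic unit, $Z'$ lies in $\Sigma_{\nu}$. Moreover $Z'$ determines $Z$. Thus $Z \mapsto Z'$ is a permutation of the finite set $\Sigma_{\nu}$. A cycle of length $c$ would give $a(Z) = l^c a(Z)$, and hence $a(Z) = 0$. So $\Sigma_{\nu}$ is empty.

It follows that $\ddiv(x) = \sum a(Z) Z$ is a finite sum, i.e.\ an element of $\Div(Y) \otimes \Z_p$. Its class in $\Pic(Y) \otimes \Z_p$ is divisible by all powers of $p$. The group $\Pic(Y)$ is finitely generated because $H^1(Y, \Oh_Y) = 0$, so this class vanishes. By flatness of $\Z_p$ there is an $x' \in D \otimes \Z_p$ with $\ddiv(x') = \ddiv(x)$.

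Represent $x - x'$ modulo $p^{\nu}$ by a function with divisor $p^{\nu} R_{\nu}$. In $\Pic(Y)$ we have $p^{\nu} [R_{\nu}] = 0$ and $p [R_{\nu+1}] = [R_{\nu}]$. Since the torsion subgroup of $\Pic(Y)$ is finite, all $R_{\nu}$ are principal. Hence $x = x'$.
\end{proof}

\section{Uniformization by a torus} \label{sec:4}

We return to the tower $(L_n)$ attached to $f$ and $p$ in section \ref{sec:2}, and set
\[
G = \Gal(L_{\infty} \oQ / K \oQ) = \varprojlim_n G_n \; , \quad G_n = \Gal(L_n \oQ / K \oQ) \; .
\]
This is the geometric iterated monodromy group of $f$. We need two known results.

The first is due to Haution \cite{Ha}. Let a finite $p$-group act on a projective variety $Y$ over an algebraically closed field. If $\dim Y < p - 1$ and $\chi(Y, \Oh_Y)$ is prime to $p$, then the group has a fixed point.

The second is due to Tate \cite{T}, cf.\ \cite{Hu} IV.4.7. Let $S$ be a $p$-Sylow subgroup of a finite group, and let $N$ be a normal subgroup of that group. If $N \cap S$ lies in the Frattini subgroup of $S$, then $N$ has a normal $p$-complement.

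In the next proposition $f$ is an arbitrary endomorphism of $K$.

\begin{prop} \label{t5}
Assume that $p > d + 1$ and that $f$ commutes with Frobenius lifts along $X$ at infinitely many primes. Then for large $n$ the group $H = \Gal(L_{\infty} \oQ / L_n \oQ)$ has a closed normal subgroup $H'$ of order prime to $p$ with $H/H' \cong \Z_p^s$ for some $s \le d$.
\end{prop}

\begin{proof}
By equivariant resolution of singularities, $G_n$ acts faithfully on a smooth projective variety $Y_n$ over $\oQ$ with function field $L_n \oQ$. Proposition \ref{t2} b), Proposition \ref{t3} and Hodge symmetry show that
\begin{equation} \label{eq:3}
H^j(Y_n, \Oh_{Y_n}) = 0 \quad \text{for } j \ge 1 \; .
\end{equation}
Thus $\chi(Y_n, \Oh_{Y_n}) = 1$. We now argue as in \cite{X}. By Haution's theorem a $p$-Sylow subgroup of $G_n$ has a fixed point on $Y_n$. It acts faithfully on the tangent space at this point, so it embeds into $\GL_d(\oQ)$. The degrees of its irreducible representations are powers of $p$, and $p > d$. Hence it is diagonalizable, and so it is abelian and generated by $d$ elements.

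Consequently a $p$-Sylow subgroup $S$ of $G$ is a $\Z_p$-module with at most $d$ generators. Choose $a \ge 1$ such that $p^a S$ is torsion-free. This subgroup is open in $S$, so for large $n$ we have $H \cap S \subset p^a S$. Then $H \cap S \cong \Z_p^s$ with $s \le d$, and $H \cap S$ lies in the Frattini subgroup $pS$ of $S$. Tate's theorem applies to the image of $H$ in $G_{\nu}$ for every $\nu \ge n$. The normal $p$-complements of these images form a projective system, and its limit is the required group $H'$.
\end{proof}

\begin{theorem} \label{t6}
Let $X$ be a model which is smooth over $\Z$. Let $f$ be a Frobenius lift along $X$ at a prime $p > d + 1$. Assume that for every $l$ in an infinite set $P$ of primes there is a Frobenius lift $\psi_l$ along $X$ which commutes with $f$. Then there is a finite Galois extension $L/K$ with
\[
L \oQ = \oQ(t_1, \ldots, t_d)
\]
for which the following holds.\\
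a) For almost all $l \in P$ the map $\psi_l$ extends to an endomorphism of $L \oQ$ with
\[
\psi_l(t_i) = c_{l,i} \, t_i^l \quad \text{for constants } c_{l,i} \in \oQ^{\times} \; .
\]
This extension preserves $L$ and commutes there with $\Gal(L/K)$.\\
b) The group $\Gamma = \Gal(L\oQ / K\oQ)$ acts on the torus $T = \spec \oQ[t_1^{\pm 1}, \ldots, t_d^{\pm 1}]$ through $T(\oQ) \rtimes \GL_d(\Z)$. In particular the geometric components of $X_{\Q}$ with function field $K \oQ$ are birational to $T/\Gamma$.
\end{theorem}

\begin{proof}
Choose $n$, $H$ and $H'$ as in Proposition \ref{t5}. Set $L = L_n$, $E = L\oQ$ and $E_{\infty} = L_{\infty} \oQ$. Let $P'$ be the infinite set of primes $l \neq p$ in $P$ for which Proposition \ref{t2} a) holds. Let $k_{\infty} = L_{\infty} \cap \oQ$, so that $E_{\infty} = L_{\infty} \otimes_{k_{\infty}} \oQ$. For $l \in P'$ we extend the automorphism $\psi_l$ of $k_{\infty}$ to $\oQ$ in any way. This extends $\psi_l$ to an endomorphism of $E_{\infty}$ which preserves $E$ and commutes with $G$. With $D = E^{\times}/\oQ^{\times}$ as before, set
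\[
W = \{ w \in D \mid \psi_l(w) = lw \text{ for all } l \in P' \} \; .
\]
Let $M \subset E_{\infty}$ be the fixed field of $H'$.

\begin{claim}
There are $u_1, \ldots, u_b \in E^{\times}$ with classes in $W$ such that $M$ is contained in the field generated over $E$ by the $p$-power roots of the $u_i$.
\end{claim}

Consider a continuous homomorphism $\chi = (\chi_{\nu}) : H \to \varprojlim \mu_{p^{\nu}}$. By Kummer theory there are $y_{\nu} \in M^{\times}$ with $h(y_{\nu}) = \chi_{\nu}(h) y_{\nu}$ for $h \in H$. The functions $y_{\nu}^{p^{\nu}} \in E^{\times}$ define an element $x \in \hat{D}$. For $l \in P'$ we have
\[
h(\psi_l(y_{\nu})) = \psi_l(\chi_{\nu}(h) y_{\nu}) = \chi_{\nu}(h)^l \, \psi_l(y_{\nu}) \; .
\]
Hence $\psi_l(y_{\nu}) / y_{\nu}^l$ lies in $E$, and therefore $\psi_l(x) = lx$. By \eqref{eq:3} and Proposition \ref{t4} we get $x \in D \otimes \Z_p$.

Write $x = \sum_i w_i \otimes z_i$ with $w_i \in D$ and with $z_i \in \Z_p$ linearly independent over $\Z$. Since $D$ is free, the equation $\psi_l(x) = lx$ implies $\psi_l(w_i) = l w_i$ for every $i$. Thus all $w_i$ lie in $W$. The field $M$ is generated over $E$ by the $y_{\nu}$ for $s$ homomorphisms $\chi$, and the claim follows.

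So far we have not used that $f$ lifts Frobenius. This enters in the next step.

\begin{claim}
The field $\oQ(u_1, \ldots, u_b)$ has transcendence degree $d$.
\end{claim}

Let $v$ be the discrete valuation of $K$ at a generic point of $X_{\F_p}$. Its residue field $\kappa$ has transcendence degree $d$ over $\F_p$. The map $f$ preserves $v$ and induces the $p$-th power map on $\kappa$. Hence the valuations $v \circ F^{\nu}$ of the fields $K_{\nu}$ are compatible, and the residue field of $\bigcup_{\nu} K_{\nu}$ is the perfect closure of $\kappa$. Extend this valuation to $\oK$. Then every algebraic extension of $\bigcup_{\nu} K_{\nu}$ has a perfect residue field.

Let $E_0$ be the field generated over $\oQ$ by all $p$-power roots of the $u_i$. Let $\tau$ be its transcendence degree, and set $M' = E E_0$. Since $M \subset M'$, the Galois group of $E_{\infty} M'$ over $M'$ embeds into $H'$ and has order prime to $p$. The corresponding residue extension is therefore separable, cf.\ \cite{ZS} VI \S\,12. The residue field of $E_{\infty} M'$ is perfect, and so the residue field $\kappa'$ of $M'$ is perfect as well.

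The residue field $\kappa_0$ of $E_0$ has transcendence degree at most $\tau$ over $\F_p$, while $\kappa'$ has transcendence degree $d$. So we can choose units $a_1, \ldots, a_{d - \tau}$ of the valuation ring of $M'$ whose residues $\bar{a}_i$ are algebraically independent over $\kappa_0$. Then the $a_i$ are algebraically independent over $E_0$, and $E_0(a_1, \ldots, a_{d-\tau})$ has residue field $\kappa_0(\bar{a}_1, \ldots, \bar{a}_{d-\tau})$. Now $M'$ is finitely generated of transcendence degree $d - \tau$ over $E_0$. Hence it is finite over $E_0(a_1, \ldots, a_{d-\tau})$, and $\kappa'$ is finite over $\kappa_0(\bar{a}_1, \ldots, \bar{a}_{d-\tau})$. For $\tau < d$ this would give $\Omega^1_{\kappa'/\kappa_0} \neq 0$, which is impossible for a perfect field $\kappa'$. This proves the claim.

After renumbering, $u_1, \ldots, u_d$ are algebraically independent. Let $T_0$ be the torus with these coordinates, and let $Y_0 \to T_0$ be its normalization in $E$. We show that this finite map is \'etale.

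Let $e$ be the degree of $E$ over $\oQ(u) = \oQ(u_1, \ldots, u_d)$. Choose $l \in P'$ with $l \nmid e$ and write $\psi = \psi_l$. We have $\psi(u_i) \in \oQ^{\times} u_i^l$, so $\psi$ defines a finite \'etale surjective morphism of schemes $\psi : T_0 \to T_0$. Over $\psi(\oQ(u)) = \oQ(u_1^l, \ldots, u_d^l)$ the fields $\oQ(u)$ and $\psi(E)$ have the coprime degrees $l^d$ and $e$. Hence they are linearly disjoint and their compositum is $E$. Normalization commutes with \'etale base change. It follows that the covering $Y_0 \to T_0$ is isomorphic to its own pullback along $\psi$.

The branch locus $B \subsetneq T_0$ of this covering therefore satisfies $B = (\psi^{\nu})^{-1}(B)$ for all $\nu$. So $B$ is stable under translation by $\mu_{l^{\nu}}^d$ for all $\nu$. The union of these groups is Zariski dense, and we conclude that $B$ is empty.

A connected finite \'etale covering of a torus over $\oQ$ is an isogeny. Thus $Y_0$ is a torus $T$ with coordinates $t_1, \ldots, t_d$, and some power of each $t_i$ is a monomial in $u_1, \ldots, u_d$. Since $D$ is torsion-free, the classes of the $t_i$ lie in $W$. This proves a).

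For b), note that $\Gamma$ preserves $W$ because it commutes with the $\psi_l$. If the class of $u \in E^{\times}$ lies in $W$, then its divisor on $T$ satisfies
\begin{equation} \label{eq:4}
\psi_l^* \, \ddiv(u) = l \, \ddiv(u) \; .
\end{equation}
Pullback along an \'etale surjection does not change the largest absolute value of a multiplicity. Hence $\ddiv(u) = 0$, and $u$ is a constant multiple of a monomial. Applying this to $u = \gamma(t_i)$ for $\gamma \in \Gamma$ gives b).
\end{proof}

\section{$\Lambda_P$-schemes} \label{sec:5}

In this section the lifts commute pairwise. The constants in Theorem \ref{t6} can then be taken to be roots of unity. For $\alpha \in \Z^d$ we write $t^{\alpha} = t_1^{\alpha_1} \cdots t_d^{\alpha_d}$. By $[m]$ we denote the map which fixes the constants and sends every $t_i$ to $t_i^m$.

\begin{cor} \label{t7}
Let $X$ be a model and $P$ an infinite set of primes. Let $(\psi_l)_{l \in P}$ be a commuting family of Frobenius lifts along $X$. Then there are an integer $N_0 \ge 1$, a Galois number field $k \supset \mu_{N_0}$ and a finite Galois extension $k(t_1, \ldots, t_d)$ of $K$ with the following properties.\\
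a) Every element of its Galois group sends each $t_i$ to a function $\zeta t^{\alpha}$ with $\zeta \in \mu_{N_0}$.\\
b) For almost all $l \in P$ the map $\psi_l$ extends to $k(t_1, \ldots, t_d)$ with $\psi_l(t_i) \in \mu_{N_0} \, t_i^l$, and $\psi_l^r = [l^r]$ for some $r \ge 1$.
\end{cor}

\begin{proof}
Shrink $X$ so that it is smooth over $\Z$. Choose $p \in P$ with $p > d + 1$ and $X_{\F_p} \neq \emptyset$, and apply Theorem \ref{t6} to $f = \psi_p$. We keep the notation of its proof. The extensions of the $\psi_l$ for $l \in P'$ commute with each other on $K_n$ and on $\mu_{p^n}$. They also commute with the Galois group, so they commute with each other on $L$.

Choose a Galois number field $k$ containing $L \cap \oQ$ such that all $t_i$ lie in $Lk$. Then $Lk = k(t_1, \ldots, t_d)$, and this field is Galois over $K$ and stable under the $\psi_l$. Fix $l_0 \in P'$ and set $r_0 = [k : \Q]$ and $m = l_0^{r_0}$. The map $\psi_{l_0}^{r_0}$ is $k$-linear on $Lk$. Let $\theta$ be its $\oQ$-linear extension to $L \oQ$. It sends $t_i$ to a constant multiple of $t_i^m$, so after rescaling the $t_i$ we have $\theta = [m]$. Set $N_0 = m - 1$, and enlarge $k$ so that it contains the scaling factors and $\mu_{N_0}$.

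Let $g$ be an element of $\Gal(Lk/K)$ or one of the $\psi_l$ for $l \in P'$. Then $g$ commutes with $\theta$ on $L$ and on $k$, hence on $Lk$. So $u = g(t_i)$ satisfies $\theta(u) = u^m$. The argument following \eqref{eq:4} gives $u = c t^{\alpha}$, and comparing constants gives $c^{m-1} = 1$. This proves a) and the first part of b).

Finally, a suitable iterate of $\psi_l$ is $k$-linear and sends $t_i$ to $\zeta_i t_i^{m'}$, where $m'$ is a power of $l$ and $\zeta_i \in \mu_{N_0}$. For $l \nmid N_0$ the map $\zeta \mapsto \zeta_i \zeta^{m'}$ is a permutation of $\mu_{N_0}$. Hence a further iterate is a pure power map.
\end{proof}

For $\Lambda_P$-schemes the uniformization is defined on the whole torus.

\begin{cor} \label{t8}
Let $X$ be a separated model with a $\Lambda_P$-structure, where $P$ is infinite. Then there is a dominant morphism
\[
\pi : T = \G^d_{m, \oQ} \longrightarrow X
\]
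such that for almost all $l \in P$ we have $\psi_l^r \circ \pi = \pi \circ [l^r]$ for some $r \ge 1$. It identifies $K\oQ$ with the field of invariants of a finite subgroup of $T(\oQ)_{\mathrm{tors}} \rtimes \GL_d(\Z)$.
\end{cor}

\begin{proof}
Corollary \ref{t7} gives a rational map $\pi$ with these properties. Let $U \subset T$ be its domain of definition. Choose $l$ and $r$ with $\psi_l^r \circ \pi = \pi \circ [m]$ for $m = l^r$. Since $\psi_l$ is a morphism, the domain of definition $U'$ of $\pi \circ [m]$ contains $U$. The open set $U'$ is stable under $\mu_m^d$, and $\pi \circ [m]$ descends to the quotient $[m](U')$. Hence $[m](U) \subset U$.

If $T \setminus U$ were non-empty, it would therefore contain a coset of $\mu_{m^{\nu}}^d$ for every $\nu$. But a non-zero polynomial of degree less than $m^{\nu}$ in each variable does not vanish on such a coset. Thus $U = T$.
\end{proof}

In particular, a finitely generated domain of characteristic zero with commuting Frobenius lifts at infinitely many primes embeds into $\oQ[t_1^{\pm 1}, \ldots, t_d^{\pm 1}]$. Iterates of almost all the lifts become power maps there. Next we show that an infinite family of lifts always produces many more.

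\begin{cor} \label{t9}
In the situation of Corollary \ref{t7} there are an affine model $X'$ with function field $K$ and a set of primes $Q$ of positive lower density which contains almost all of $P$, such that $X'$ has a $\Lambda_Q$-structure inducing the given $\psi_l$ for $l \in P \cap Q$.
\end{cor}

\begin{proof}
Set $R = \Oh_k[t_1^{\pm 1}, \ldots, t_d^{\pm 1}]$. By Corollary \ref{t7} a), this ring is stable under the Galois group of $k(t_1, \ldots, t_d)$ over $K$. Its ring of invariants $A = R \cap K$ is finitely generated and has fraction field $K$. Set $X' = \spec A$.

For almost all $l \in P$ the map $\psi_l$ preserves $R$, and hence $A$. Since $X$ and $X'$ have a common non-empty open subscheme whose complement in $X'$ contains no component of almost any fibre, $\psi_l(a) - a^l$ vanishes at the generic points of $X'_{\F_l}$ for $a \in A$. For almost all $l$ this fibre is reduced, so $\psi_l$ is a Frobenius lift of $A$.

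Now let $l \notin P$ be a prime which splits completely in $k$ and does not divide $N_0$. Then $l \equiv 1$ modulo $N_0$, and $[l]$ is a Frobenius lift of $R$. By Corollary \ref{t7} it commutes with the Galois group and with almost all of the given lifts, the exceptions being independent of $l$. Since $lR \cap A = lA$, it restricts to a Frobenius lift of $A$. The completely split primes have density $1/[k : \Q]$, which proves the assertion.
\end{proof}

The following examples show that the hypothesis on $P$ cannot be weakened, and that $Q$ cannot be required to contain almost all primes.

\begin{exmp} \label{t10}
Let $P$ be a finite set of primes and let $a$ be their product. Let $X$ be the smooth locus over $\Z$ of the projective cubic
\[
y^2 + xy = x^3 + a \; .
\]
This is a commutative group scheme whose generic fibre is an elliptic curve. For $l \in P$ its fibre is the split torus $\G_m$ over $\F_l$, on which multiplication by $l$ is the absolute Frobenius. The multiplications by the primes of $P$ therefore define a $\Lambda_P$-structure on $X$. However, an elliptic curve is not dominated by a torus. Thus the conclusion of Corollary \ref{t8} fails for every finite set $P$, although the dominant morphism $\pi$ exists for every infinite one.
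\end{exmp}

\begin{exmp} \label{t11}
Let $k$ be a non-abelian Galois number field and let $P$ be the set of primes which split completely in $k$. The identity maps define a $\Lambda_P$-structure on $X = \spec \Oh_k$. At an unramified prime $l$, a Frobenius lift along a model of $k$ exists only if the Frobenius class of $l$ is central. So the family does not extend to almost all primes, even birationally. This example also shows that the abelian Galois action found in \cite{B} and \cite{BS1} does not persist for general infinite sets $P$.
\end{exmp}

\begin{rem}
Our results describe $X$ birationally, together with the morphism $\pi$. They do not classify the models inside a birational class. The assumption that the lifts $\psi_l$ are defined along the fibres of one fixed model enters only through Proposition \ref{t3}. We do not know whether it suffices to have them defined at the generic points of the fibres. The base ring $\Z$ is essential for that proposition, as elliptic curves with complex multiplication show over imaginary quadratic fields.
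\end{rem}

\end{document}
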